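# Universality of the Airy–Poisson transition for non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akemann and Bender proved that the rightmost eigenvalues of the Gaussian chiral non-Hermitian ensemble undergo a transition from Airy to Poisson statistics. We prove that this transition is universal. It holds, with the same scaling constants, for general entry distributions with $4+\omega$ moments, in both the chiral and the elliptic ensemble. The law of the rightmost eigenvalue is obtained in every regime of non-Hermiticity.

## 1. Introduction

### 1.1 The models

Let $\tau=\tau_n\in[0,1)$. We consider two $N\times N$ matrices $X$.

**Chiral model.** Fix an integer $\nu\ge0$, and put $N=2n+\nu$ and $M=2n$. For complex $n\times(n+\nu)$ matrices $P,Q$, let
$$X=\begin{pmatrix}0&\Phi\\ \Psi&0\end{pmatrix},\qquad \Phi=\sqrt{1+\tau}\,P+\sqrt{1-\tau}\,Q,\qquad \Psi=\sqrt{1+\tau}\,P^*-\sqrt{1-\tau}\,Q^*.$$
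Its *entry vectors* are $2\sqrt n\,(P_{ij},Q_{ij})\in\mathbb C^2=\mathbb R^4$.

**Elliptic model.** Put $N=M=n$. For Hermitian $H,W$, let
$$X=\sqrt{(1+\tau)/2}\,H+i\sqrt{(1-\tau)/2}\,W.$$
Its entry vectors are $\sqrt{2n}\,(H_{ij},W_{ij})\in\mathbb R^4$ for $i<j$, and $\sqrt n\,(H_{ii},W_{ii})\in\mathbb R^2$.

**Assumption (H).** The entry vectors $\xi$ are independent and centred, with identity covariance matrix. They satisfy $\mathbb E|\xi|^{4+\omega}\le C_0$ for some fixed $\omega\in(0,1]$ and $C_0$.

The laws may depend on $n$ and on the position, and they may be discrete or asymmetric. We write $X^G$ for the matrix with Gaussian entry vectors.

### 1.2 Previous results

Put $\sigma_n=M^{1/6}\sqrt{1-\tau}$, and suppose $\sigma_n\to\sigma\in[0,\infty]$.

If $\sigma<\infty$, let $a_n=M^{-2/3}$, $b_n=\sigma_nM^{-2/3}$ and $c_n=1+\tau$. Let $Z_\sigma$ be the determinantal process on $\mathbb R^2$ with the interpolating Airy kernel
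$$\frac{e^{-\frac12(y_1^2+y_2^2)+\frac16\sigma^6+\frac12\sigma^2(\zeta_1+\bar\zeta_2)}}{\sqrt\pi}\int_0^\infty e^{\sigma^2t}\,\mathrm{Ai}\Big(\zeta_1+\frac{\sigma^4}4+t\Big)\mathrm{Ai}\Big(\bar\zeta_2+\frac{\sigma^4}4+t\Big)dt,$$
where $\zeta_j=x_j+i\sigma y_j$. The first coordinates of $Z_0$ form the Airy point process.

If $\sigma=\infty$, put $\hat\tau=(1+\tau)/2$ and
$$a_n=\frac{\hat\tau^{1/2}\sigma_nM^{-2/3}}{\sqrt{6\log\sigma_n}},\qquad b_n=\frac{\hat\tau^{-1/4}\sigma_n^{5/2}M^{-2/3}}{(6\log\sigma_n)^{1/4}},$$
$$c_n=1+\tau+a_n\Big(3\log\sigma_n-\tfrac54\log(6\log\sigma_n)-\log(2\pi\hat\tau^{3/4})\Big).$$
Let $Z_\infty$ be the Poisson process with intensity $\pi^{-1/2}e^{-x-y^2}$.

Let $F_\sigma$ be the distribution function of the largest first coordinate in $Z_\sigma$. Thus $F_0$ is the Tracy–Widom law and $F_\infty$ is the Gumbel law. Rescale the eigenvalues $z_j$ of $X$ by
$$\hat x_j=(\operatorname{Re}z_j-c_n)/a_n,\qquad \hat y_j=\operatorname{Im}z_j/b_n.$$

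**Theorem A** (chiral: Akemann–Bender [AB, Theorem 3, Proposition 4]; elliptic: Bender [B, Theorem 2.5]). *For $X=X^G$, the process $\{(\hat x_j,\hat y_j)\}$ converges in distribution to $Z_\sigma$, and $\mathbb P(\max_j\hat x_j\le t)\to F_\sigma(t)$ for every $t$.*

Point processes carry the vague topology throughout.

Universality of this transition was conjectured in [B] and [AP1], and it is the first question asked in [AB]. The later results on the transition that I know concern exactly solvable models. Akemann and Phillips [AP2] treated the real and symplectic elliptic ensembles. Byun and Noda [BN] treated the complex and symplectic Wishart versions, including non-integer $\nu$. For the Gaussian chiral model at $\tau=0$, Ma and Meng [MM] found the rate of convergence to the Gumbel law.

For general entries, the known results closest to ours are these:

- In the Hermitian case $\tau=1$, Tracy–Widom universality is due to Soshnikov [So], and to Lee and Yin [LY] under optimal tail conditions.
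- For i.i.d. matrices (the elliptic model at $\tau=0$) with all moments finite, Cipolloni, Erdős and Schröder [CES] proved local edge universality. Cipolloni, Erdős and Xu [CEX] proved the Gumbel and Poisson limits.
- For $1-\tau=O(1/n)$, Osman [Osm] proved universality in the bulk of the elliptic model.

### 1.3 New results

**Theorem 1.** *Let $X$ be the chiral or the elliptic model. Assume (H), and let $\sigma_n\to\sigma\in[0,\infty]$.*

*(a) For every $t$, $\ \mathbb P(\max_j\hat x_j\le t)\to F_\sigma(t)$.*

*(b) If $\sigma\in(0,\infty]$, or if $\sigma=0$ and $1-\tau_n\ge M^{-1/2}$, then $\{(\hat x_j,\hat y_j)\}$ converges in distribution to $Z_\sigma$.*

*(c) If $\sigma=0$, then $\{\hat x_j\}$ converges in distribution to the Airy point process.*

To my knowledge, this is the first proof that $Z_\sigma$ and $F_\sigma$, for $0<\sigma<\infty$, occur for general entry distributions. The Gumbel and Poisson limits also appear to be new for the chiral model at every $\tau$, and for the elliptic model at $\tau\neq0$. For i.i.d. matrices, the theorem lowers the moment assumption in the rightmost-eigenvalue result of [CEX] to $4+\omega$.

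One assertion of Theorem A is not extended here: the law of the imaginary parts when $1-\tau_n<M^{-1/2}$.

Theorem 1 follows from a comparison theorem valid for every sequence $\tau_n\in[0,1)$. Put
$$\varepsilon=1-\tau,\qquad x_*=1+\tau,\qquad s=\frac{1-\tau^2}{M},\qquad \ell=\max(M^{-2/3},\sqrt s).$$
Fix $A\ge1$. Choose $L=L_n\in[1,\sqrt{\log M}]$ and $s_*\in\{s,\ell^2\}$, subject to $s_*\ge M^{-3/2}$. Define
$$\mathcal D=\{z:\ |z|\le A,\ \operatorname{Re}z\ge x_*+(L-A)\ell\},\qquad d=\frac{\sqrt{s_*}}{AL}.$$
Note that $\varepsilon/M\le s\le 2\varepsilon/M$ and $s\le s_*\le\ell^2\le1/M$.

Take a fixed number of open rectangles, possibly depending on $n$, with closures in $\mathcal D$. Let $\Gamma$ be the union of their boundaries. Let $\mathcal N(X)$ be the vector of the numbers of eigenvalues in the rectangles, counted with algebraic multiplicity.

**Theorem 2.** *Under (H), uniformly over sets $\mathcal A$ of integer vectors,*
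$$\mathbb P(\mathcal N(X)\in\mathcal A)\ \ge\ \mathbb P\big(\mathcal N(X^G)\in\mathcal A,\ \operatorname{dist}(\Gamma,\operatorname{spec}X^G)\ge d\big)-o(1).$$
*In particular,*
$$d_{TV}\big(\mathcal N(X),\mathcal N(X^G)\big)\le\mathbb P\big(\operatorname{dist}(\Gamma,\operatorname{spec}X^G)<d\big)+o(1).\tag{1}$$

### 1.4 Method

The count $\mathcal N$ is locally constant wherever the resolvent is bounded on $\Gamma$. So the product of $\mathbf 1\{\mathcal N\in\mathcal A\}$ with a smooth cutoff on the resolvent entries is a smooth function of the matrix. We compare expectations of this one function. Resolvent estimates are then needed only for $X^G$. We use no Hermitization, and no local law or least singular value bound for $X$.

Several ingredients come from earlier work. Moment comparison for eigenvalues and resolvents goes back to [TV, EYY]. The Bernoulli interpolation is that of [KY]. The passage through a bounded ensemble with matching moments follows [LY]. The Schur recursion in Lemma 7 is in the spirit of [CM].

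Constants $C,c>0$ may depend on fixed parameters, but not on $n,\tau,z$. We always take $n$ large. An event has *overwhelming probability* if its complement has probability $O(N^{-D})$ for every $D$.

## 2. Comparison of eigenvalue counts

Each entry vector $\xi_e$ determines the entries $X_{ij},X_{ji}$ for one *cell* $e=\{i,j\}$. With $y_e=N^{-1/2}\xi_e$, we can write
$$X=X(y)=\sum_{e,a}y_{e,a}E_{e,a}.$$
For $i<j$, we have $E_{e,a}=p_ae_ie_j^T+p_a'e_je_i^T$, where $p_a,p_a'$ are bounded and independent of the cell. For $i=j$, $E_{e,a}$ is a bounded multiple of $e_ie_i^T$.

Let $\Gamma_0\subset\Gamma$ be an $N^{-2}$-net with at most $N^3$ points. Let $m:\Gamma_0\to\mathbb C$ be deterministic with $|m|\le C$. Let $\mathcal V$ be a deterministic set of at most $N^2$ real unit vectors that contains the standard basis. Write $R(z)=(z-X)^{-1}$ and $R_{uv}=u^TRv$, with the index $i$ standing for $e_i$. Set
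$$\Lambda(y)=\max_{z\in\Gamma_0,\ u,v\in\mathcal V}\big|u^T(R(z)-m(z))v\big|,$$
with $\Lambda=\infty$ if $\Gamma_0$ meets the spectrum.

**Proposition 3.** *Fix $\delta>0$. Let $N^{-1/4}\le\theta\le1/3$, $\eta=N^{-\delta}$ and $q=\theta\eta^2$. Let $y,y'$ be two families of independent cell vectors, bounded by $q$, with fourth moments $O(N^{-2})$. Suppose their moments of orders one and two differ by $O(N^{-2})$. Put*
$$\kappa_e^{abc}=N^{3/2}\,\mathbb E\big[y_{e,a}y_{e,b}y_{e,c}-y'_{e,a}y'_{e,b}y'_{e,c}\big]=O(1).$$
*Let $\kappa^{abc}$ be the matrix with entry $\kappa_e^{abc}$ at $(i,j)$ when $e=\{i,j\}$ is a cell with $i<j$, and zero elsewhere. Then*
$$\mathbb P\big(\mathcal N(y)\in\mathcal A,\ \Lambda(y)\le2\theta\big)\ge\mathbb P\big(\mathcal N(y')\in\mathcal A,\ \Lambda(y')\le q\big)-C\eta^{-4}\mathcal E$$
*in each of the following cases:*

*(i) All $\kappa_e^{abc}=O(N^{-1/2})$, and $\mathcal E=\theta$.*

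*(ii) $\mathcal V$ contains the normalized nonzero rows and columns of every $\kappa^{abc}$, and $\mathcal E=\theta+N^{1/2}\theta^3$.*

**Proof.**

*Step 1: the test function.* Let $f=(f_\alpha)_{\alpha\le J}$ list the real and imaginary parts of the numbers $\theta^{-1}u^T(R(z)-m(z))v$ in the definition of $\Lambda$. Then $J\le2N^7$. Fix an integer $p\ge2$ with $J\eta^{2p}\le1$. Take a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Define
$$G(f)=\chi\Big(\sum_\alpha f_\alpha^{2p}\Big),\qquad F(y)=G(f(y))\,\mathbf 1\{\mathcal N(y)\in\mathcal A\},$$
with $F=0$ where $\Lambda=\infty$. Then
$$\mathbf 1\{\mathcal N\in\mathcal A,\ \Lambda\le q\}\le F\le\mathbf 1\{\mathcal N\in\mathcal A,\ \Lambda\le2\theta\}.\tag{2}$$

On the open set $\{\Lambda<1\}$ we have $\|R(z)\|\le CN$ for $z\in\Gamma_0$. There, no eigenvalue lies within $N^{-2}$ of $\Gamma_0$, so none lies on $\Gamma$. Hence $\mathcal N$ is locally constant and $F$ is smooth on this set. Since $F$ vanishes outside the closed subset $\{\Lambda\le2\theta\}$, it is smooth everywhere.

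We will use the following bound, valid for every $f$ and $1\le k\le4$:
$$\sum_{\alpha_1,\dots,\alpha_k}\ \sup_{\|f'-f\|_\infty\le\eta}|\partial_{\alpha_1}\cdots\partial_{\alpha_k}G(f')|\le C\eta^{-k}.\tag{3}$$
Indeed, the left side vanishes unless $\|f\|_{2p}\le2$. In that case the numbers $t_\alpha=|f_\alpha|+\eta$ satisfy $\sum t_\alpha^{2p}\le3^{2p}$. The $r$-th derivative of $(f'_\alpha)^{2p}$ is at most $Ct_\alpha^{2p-r}\le C\eta^{-r}t_\alpha^{2p}$ in absolute value. The chain rule gives (3).

*Step 2: the form of the derivatives.* We have $\partial R/\partial y_{e,a}=RE_{e,a}R$. Consider a derivative of $G(f(y))$ of order $1\le r\le4$ in the cell $\{i,j\}$. It is a linear combination of $O(1)$ expressions
$$\sum_{\alpha_1,\dots,\alpha_k}\partial_{\alpha_1}\cdots\partial_{\alpha_k}G(f)\ \Pi_{ij},\qquad 1\le k\le r.\tag{4}$$
The coefficients are bounded, and are the same for all off-diagonal cells.

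The monomial $\Pi_{ij}$ is $\theta^{-k}$ times a product of $k$ chains. If $\alpha_l$ has data $(z,u,v)$, the $l$-th chain is
$$R_{ua_1}R_{b_1a_2}\cdots R_{b_{r_l}v}$$
evaluated at $z$, or its complex conjugate. Here each $(a_h,b_h)$ is $(i,j)$ or $(j,i)$, and $\sum_l r_l=r$.

So there are $2k$ *outer* factors, at the ends of the chains, and $r-k$ *inner* factors. For an off-diagonal cell, each of the symbols $i,j$ fills exactly $r$ of the slots $a_h,b_h$.

For fixed $\alpha_1,\dots,\alpha_k$, let $B_i=1+\theta^{-1}\sum_u|u_i|$, where the sum runs over their $2k$ test vectors. Since $\theta\ge N^{-1/4}$,
$$\sum_iB_i^4\le C(N+\theta^{-4})\le CN.\tag{5}$$
Suppose $\|f\|_\infty\le2$. An outer factor with slot $i$ is then at most $C(\theta+|u_i|)\le C\theta B_i$, and inner factors are at most $C$. Hence, for diagonal cells as well,
$$|\Pi_{ij}|\le C\theta^kB_i^4B_j^4.\tag{6}$$

*Step 3: an absolute bound.* Let $y$ be any configuration with all $|y_e|\le q$. Write $y^{e\to x}$ for $y$ with cell $e$ replaced by $x$. Define
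$$S_e(y)=\max_{1\le r\le4}\ \sup_{|x|\le q}|\nabla_e^rF(y^{e\to x})|.$$
This does not depend on $y_e$. We claim that
$$\sum_eS_e(y)\le C\eta^{-4}N^2\theta.\tag{7}$$

If $S_e(y)\ne0$, there is $|x_0|\le q$ with $\|f(y^{e\to x_0})\|_\infty\le1$. Changing $x_0$ to any $|x|\le q$ adds to $X$ a matrix $E$ of norm $O(q)$, supported on $\{i,j\}^2$. The corresponding block of $R$ is bounded. So the new resolvent exists, and differs from $R$ by $RE(I-RE)^{-1}R$.

For $u,v\in\mathcal V$, the $(u,v)$ entry of this difference involves only $R_{ua},R_{ab},R_{bv}$ with $a,b\in\{i,j\}$. These are bounded, so $f$ changes by $O(q/\theta)=O(\eta^2)$ in the maximum norm. This applies in particular to $x=y_e$. Therefore, for all $|x|\le q$,
$$\|f(y^{e\to x})-f(y)\|_\infty\le\eta,\qquad\|f(y^{e\to x})\|_\infty\le2.$$
Now insert (6) in (4), sum over cells using (5), and apply (3) at the single point $f(y)$. This proves (7).

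*Step 4: cancellation at third order.* In case (ii), we claim that for every $y$ and $a,b,c$,
$$\Big|\sum_e\kappa_e^{abc}\,\partial_{e,a}\partial_{e,b}\partial_{e,c}F(y)\Big|\le C\eta^{-3}\big(N^2\theta^3+N^{3/2}\theta\big).\tag{8}$$
We may assume $\|f(y)\|_\infty\le1$. The derivatives of $G$ in (4) do not depend on the cell. By (3), it suffices to fix $\alpha_1,\dots,\alpha_k$ and one monomial with $r=3$, and to bound its sum over cells against $\kappa=\kappa^{abc}$.

Diagonal cells contribute at most
$$C\sum_i\theta^kB_i^{2k}\le C(N\theta+\theta^{-3})\le CN^{3/2}\theta.$$

For off-diagonal cells, write $R^\circ=R-m$. Rows and columns of $\kappa$ have norm $O(\sqrt N)$, and their directions lie in $\mathcal V$. So for $u\in\mathcal V$,
$$\Big|\sum_j\kappa_{ij}R^\circ_{uj}\Big|\le C\theta\sqrt N,\qquad\Big|\sum_j\kappa_{ij}R_{uj}\Big|\le C\sqrt N.\tag{9}$$
The same bounds hold after transposing $\kappa$ or $R$, or conjugating $R$.

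Expand every inner factor of the form $R_{ii}$ or $R_{jj}$ as $m+R^\circ_{ii}$ or $m+R^\circ_{jj}$. All inner factors other than $m$ are now $O(\theta)$. Each resulting term has $k+3$ factors, of which at most two are $m$.

- **No factor $m$.** The term is at most $C\theta^3B_i^3B_j^3$. Its sum is $O(N^2\theta^3)$ by (5).

- **One factor $m$.** Say it comes from $R_{jj}$. Exactly one $j$-slot remains. It lies in a factor $R_{uj}$ or $R_{ju}$, or a conjugate, with $u\in\mathcal V$ (possibly $u=e_i$). By (9), summing this factor over $j$ gives $O(\sqrt N)$. The other $k+1$ factors have product at most $C\theta^{k+1}B_i^3$. Including the prefactor $\theta^{-k}$ and summing over $i$ gives $O(N^{3/2}\theta)$.

- **Two factors $m$.** Then $k=1$. Up to conjugation and exchange of $i,j$, the term is $\theta^{-1}m^2R_{ui}R_{jv}$. Write $R_{ui}=mu_i+R^\circ_{ui}$. By (9),
$$\Big|\sum_{i,j}\kappa_{ij}R_{ui}R_{jv}\Big|\le C\sqrt N\sum_i|u_i|+C\theta\sqrt N\sum_j|R_{jv}|\le C(N+N^{3/2}\theta^2).$$
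Dividing by $\theta\ge N^{-1/4}$ gives $O(N^{3/2}\theta)$.

This proves (8).

*Step 5: interpolation.* Take $y,y'$ independent. Let $y^t$ take each cell, independently, from $y$ with probability $t$ and from $y'$ otherwise. Then
$$\frac{d}{dt}\mathbb EF(y^t)=\sum_e\mathbb E\big[F((y^t)^{e\to y_e})-F((y^t)^{e\to y'_e})\big].$$
Taylor-expand both terms to third order in cell $e$ around $0$. The constant terms cancel. The terms of orders one and two, and the remainders, contribute $O(N^{-2})\sum_e\mathbb ES_e(y^t)$. In case (i), so do the third-order terms.

In case (ii), the third-order terms equal
$$\tfrac16N^{-3/2}\sum_{a,b,c}\sum_e\kappa_e^{abc}\,\mathbb E\,\partial_{e,a}\partial_{e,b}\partial_{e,c}F\big((y^t)^{e\to0}\big).$$
Replace $(y^t)^{e\to0}$ by $y^t$. This again costs $O(N^{-2})\sum_e\mathbb ES_e(y^t)$, because $\mathbb E|y^t_e|=O(N^{-1/2})$ and $S_e(y^t)$ is independent of $y^t_e$. Now (8) applies.

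Together with (7), this gives $|\mathbb EF(y)-\mathbb EF(y')|\le C\eta^{-4}\mathcal E$ in both cases. The proposition follows from (2). ∎

## 3. The Gaussian resolvent

In this section $X=X^G$.

**Proposition 4.** *There is a deterministic function $m$ on $\mathcal D$, with $|m|\le C$, such that for all fixed $\delta,D>0$,*
$$\mathbb P\Big(\operatorname{dist}(z,\operatorname{spec}X)\ge d,\ \ |u^*(R(z)-m(z))v|>M^{-1/4+\delta}\Big)=O(M^{-D}),$$
*uniformly in $z\in\mathcal D$ and in deterministic unit vectors $u,v$.*

In the elliptic model, let $w_1,\dots,w_n$ be the eigenvalues. In the chiral model, let them be the eigenvalues with positive real part; the remaining eigenvalues are the $-w_k$ and $\nu$ zeros.

By [B, AB, Osb], the $w_k$ form a determinantal process whose kernel is an orthogonal projection of rank $n$. Its intensity at $w=x+iy$ is
$$\rho(w)=\frac{n\,e^{-n\left(\frac{x^2}{1+\tau}+\frac{y^2}{1-\tau}\right)}}{\pi\sqrt{1-\tau^2}}\sum_{k<n}\frac{\tau^k}{k!}\big|He_k(\sqrt{n/\tau}\,w)\big|^2$$
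in the elliptic model. In the chiral model, for $x>0$ and $\lambda=w^2$, it is
$$\rho(w)=\frac{8n^{2+\nu}|\lambda|^{\nu+1}}{\pi(1-\tau^2)}\,e^{\frac{2n\tau\operatorname{Re}\lambda}{1-\tau^2}}K_\nu\Big(\frac{2n|\lambda|}{1-\tau^2}\Big)\sum_{k<n}\frac{\tau^{2k}k!}{(k+\nu)!}\big|L_k^\nu(n\lambda/\tau)\big|^2.$$
The case $\tau=0$ is understood by continuity.

For bounded real $h\ge-1$,
$$\mathbb E\prod_k(1+h(w_k))\le\exp\int h\rho.\tag{10}$$
Indeed, by Andréief's identity the left side is $\det(I+T)$, where $T$ is the compression of multiplication by $h$ to the range of the projection. Here $I+T\ge0$ and $\operatorname{Tr}T=\int h\rho$.

### 3.1 Bounds on the intensity

**Lemma 5.** *For $x\ge1/4$, put $\mu=\ell+(x_*-x)_+$ and $h=1/(M\mu)$. Then*
$$\rho(x+iy)\le\frac{1+C/M}{\pi s},\tag{11}$$
$$\rho(x+iy)\le\frac{CM}{\sqrt{\varepsilon(\varepsilon+h)}}\exp\Big(-\frac{c(x-x_*)_+}{\ell}-\frac{cy^2}{\mu\,\varepsilon(\varepsilon+h)}\Big).\tag{12}$$
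*In particular,*
$$\rho(x+iy)\le Cs^{-1}e^{-c(x-x_*)_+/\ell},\qquad\int\rho(x+iy)\,dy\le CM\sqrt\mu\,e^{-c(x-x_*)_+/\ell}.\tag{13}$$

**Proof.** First let $h\in[0,1/2]$ be arbitrary, and put $t=e^{-h}$. Multiply the $k$-th summand of $\rho$ by $t^{k-n}\ge1$ in the elliptic case, and by $t^{2(k-n)}\ge1$ in the chiral case. Extend the sum to all $k\ge0$. It can then be evaluated by the Mehler and Hardy–Hille formulas:
$$\sum_k\frac{r^k}{k!}|He_k(a)|^2=\frac1{\sqrt{1-r^2}}\exp\frac{r|a|^2-r^2\operatorname{Re}a^2}{1-r^2},$$
$$\sum_k\frac{r^{2k}k!}{(k+\nu)!}|L_k^\nu(a)|^2=\frac{(r|a|)^{-\nu}}{1-r^2}\exp\Big(-\frac{2r^2\operatorname{Re}a}{1-r^2}\Big)I_\nu\Big(\frac{2r|a|}{1-r^2}\Big),$$
both taken at $r=t\tau$.

In the chiral case, both Bessel functions have arguments $U,V\ge cM$, since $|w|\ge1/4$. Hence $K_\nu(U)I_\nu(V)=(1+O(1/M))\,e^{V-U}/(2\sqrt{UV})$. The two models then give the same bound:
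$$\rho(w)\le\frac{(1+C/M)e^{Ch}M}{\pi\sqrt{(1-\tau^2)(1-t^2\tau^2)}}\exp\Big(Mh-\frac{M(1-t)x^2}{(1+\tau)(1+t\tau)}-\frac{M(1-t)y^2}{(1-\tau)(1-t\tau)}\Big).$$
Taking $h=0$ gives (11).

Next, the quantity
$$\frac{(1-t)(1+\tau)}{1+t\tau}=\frac{2\tanh(h/2)}{1+\frac{1-\tau}{1+\tau}\tanh(h/2)}$$
lies in $[ch,h]$ and is at least $h-Ch^2(h+\varepsilon)$. Also $1-t\tau\asymp\varepsilon+h$. So the exponent in the bound is at most
$$CMh^2(h+\varepsilon)+CMh(x_*-x)_+-cMh(x-x_*)_+-\frac{cMhy^2}{\varepsilon(\varepsilon+h)}.$$
For $h=1/(M\mu)\le1/(M\ell)$, the first two terms are bounded. This gives (12), and (13) follows from it. ∎

Fix $z\in\mathcal D$, and note that $\operatorname{Re}z\ge3/4$. Define
$$g(w)=\frac{s_*}{\max(|z-w|,d)^2}.$$

**Lemma 6.** *We have*
$$\exp\int g\rho\le s_*M^{3/2}e^{CL},\qquad\int g^k\rho\le C_k\quad(k\ge2),\qquad\int\frac{\rho(w)\,d^2w}{\max(|z-w|,d)}\le CM.$$
*In particular, $\int g\rho=O(\log M)$.*

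**Proof.** On $\{x<1/4\}$ we have $|z-w|\ge1/2$ and $g\le4/M$. Since $\int\rho=n$, this region contributes $O(1)$ to the first two integrals and $O(M)$ to the third. From now on we integrate over $x\ge1/4$.

Because $\operatorname{Re}z\ge x_*-A\ell$, we have $\mu\le C(\ell+|x-\operatorname{Re}z|)$. The second bound in (13) therefore gives, for every $r>0$,
$$\int\frac{\rho(w)\,d^2w}{\max(|z-w|,r)^2}\le CM\int_{\mathbb R}\frac{\sqrt{\ell+|u|}}{\max(|u|,r)^2}\,du\le CM\frac{\sqrt{\ell+r}}r.\tag{14}$$

*First bound.* If $\ell=M^{-2/3}$, then (14) with $r=d$ gives $\int g\rho\le CLM\sqrt{s_*\ell}\le CL$. This suffices because $s_*M^{3/2}\ge1$.

Otherwise $s_*=s=\ell^2$. Put $r=\max(\varepsilon^2,\ell)$, and cover the domain by four regions.

- The disc $|w-z|\le\ell$ contributes at most $C(1+\log(\ell/d))\le CL$, by (11).
- The region $|w-z|>r$ contributes at most $CsM/\sqrt r\le C$, by (14).
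- On the region $|w-z|>\ell$, $x>\operatorname{Re}z$, (13) gives $\rho\le Cs^{-1}e^{-c(x-\operatorname{Re}z)/\ell}$. It contributes at most $C\ell\int_{\mathbb R}\max(|y|,\ell)^{-2}dy\le C$.
- The half-annulus $\ell<|w-z|\le r$, $x\le\operatorname{Re}z$ contributes at most $(1+C/M)\log(r/\ell)$, by (11).

Thus $\exp\int g\rho\le e^{CL}\max(1,\varepsilon^2/\sqrt s)$. This suffices because $\varepsilon^2\le\varepsilon^{3/2}\le(sM)^{3/2}$.

*Second bound.* Let $g_0=\min(1,s_*|z-w|^{-2})$. For $x_1\ge1/4$,
$$\int_{x\ge x_1}g_0^2\rho\le Ce^{-c(x_1-x_*)_+/\ell}.$$
If $s_*=s$, this follows from the first bound in (13). Otherwise $s_*=\ell^2=M^{-4/3}$, and it follows from $g_0^2\le g_0$ and the calculation (14) with $r=\ell$, keeping the exponential factor of (13).

Everywhere we have $g\le(AL)^2g_0$. On $\{x<x_*+L\ell/2\}$ we even have $g\le Cg_0$. This is clear if $L\le4A$. If $L>4A$, then $|z-w|\ge\ell$ on that set, so $g=g_0$ there. Therefore
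$$\int g^k\rho\le C_k(1+L^{2k}e^{-cL})\le C_k'.$$

*Third bound.* The region $|z-w|\ge1/2$ contributes at most $2n$. By (13), the rest contributes at most
$$CM\int_{-1/2}^{1/2}\frac{\sqrt{\ell+|u|}}{\max(|u|,d)}\,du\le CM(1+\sqrt\ell\log M)\le CM.\qquad∎$$

### 3.2 The Hilbert–Schmidt norm

We use the Schur forms of the two Gaussian models. Let $\beta=1$ in the elliptic case and $\beta=2$ in the chiral case.

*Elliptic model.* The density is proportional to $\exp(-s^{-1}(\operatorname{Tr}XX^*-\tau\operatorname{Re}\operatorname{Tr}X^2))$. The Jacobian of the Schur decomposition depends only on the eigenvalues. So $X$ is unitarily equivalent to an upper triangular matrix with diagonal $(w_k)$. Given the diagonal, the entries above it are independent centred circular complex Gaussians of variance $s$.

*Chiral model.* The density is proportional to
$$\exp\big(-(2s)^{-1}(\|\Phi\|_{HS}^2+\|\Psi\|_{HS}^2-2\tau\operatorname{Re}\operatorname{Tr}\Phi\Psi)\big).$$
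The generalized Schur decomposition [Osb] gives unitaries $U,V$ such that $U^*\Phi V$ and $V^*\Psi U$ vanish below their diagonals $(\phi_k)$ and $(\psi_k)$. Here $\phi_k\psi_k=w_k^2$, and the Jacobian is proportional to
$$\prod_k|\psi_k|^{2\nu}\prod_{j<k}|w_j^2-w_k^2|^2.$$
Since $\operatorname{Tr}\Phi\Psi=\sum\phi_k\psi_k$, the entries above the diagonals are independent centred circular complex Gaussians of variance $2s$, independent of the diagonals.

Write $|\psi_k|^2=|w_k|^2e^{t_k}$ and $|\phi_k|^2=|w_k|^2e^{-t_k}$. Given $(w_k)$, the $t_k$ are independent, with densities proportional to
$$\exp\big(\nu t-s^{-1}|w_k|^2\cosh t\big).\tag{15}$$
Interlacing the two bases makes $X$ block upper triangular. Its diagonal blocks are $\begin{pmatrix}0&\phi_k\\\psi_k&0\end{pmatrix}$ for $k\le n$, followed by $\nu$ zero blocks of size one.

In both models, let $T_k$ be the part of the $k$-th block column above the diagonal block. Each row of $T_k$ contains at most one nonzero entry, and that entry has variance $\beta s$.

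**Lemma 7.** *Fix $\delta>0$. With overwhelming probability, uniformly in $z\in\mathcal D$, either $\operatorname{dist}(z,\operatorname{spec}X)<d$ or $\|R(z)\|_{HS}\le M^{3/4+\delta}$.*

**Proof.** Condition on the diagonal blocks. Let $G_k$ be the resolvent of the $k$-th block, and let $\gamma_k$ be $\beta$ times the largest squared norm of a row of $G_k$. Let $R_k$ be the resolvent of the submatrix formed by the first $k$ blocks. Set $Y_0=s_*^{-1}$ and $Y_k=s_*^{-1}+\|R_k\|_{HS}^2$. Block inversion gives
$$\Delta_k:=Y_k-Y_{k-1}=\|G_k\|_{HS}^2+\|R_{k-1}T_kG_k\|_{HS}^2.$$
With $\mathbb E_k$ the expectation over $T_k$,
$$\mathbb E_k\Delta_k\le\gamma_k+s\gamma_k\|R_{k-1}\|_{HS}^2\le s_*\gamma_kY_{k-1}.$$
The variable $\Delta_k$ is a nonnegative constant plus a sum of squared moduli of Gaussians. Minkowski's inequality therefore gives $\mathbb E_k\Delta_k^j\le C_j(\mathbb E_k\Delta_k)^j$. So for every integer $p\ge2$,
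$$\mathbb E_kY_k^p\le Y_{k-1}^p\Big(1+p\,s_*\gamma_k+C_p\big[(s_*\gamma_k)^2+(s_*\gamma_k)^p\big]\Big).\tag{16}$$

We claim that, with overwhelming probability,
$$\gamma_k\le(1+2M^{-1/4})|z-w_k|^{-2}+C\qquad\text{for all }k\le n.\tag{17}$$
This is trivial in the elliptic model. In the chiral model, the parallelogram law gives
$$\gamma_k=\frac{2\big(|z|^2+\max(|\phi_k|^2,|\psi_k|^2)\big)}{|z^2-w_k^2|^2}\le e^{|t_k|}\Big(\frac1{|z-w_k|^2}+\frac1{|z+w_k|^2}\Big),$$
and $|z+w_k|\ge3/4$.

If $|w_k|\ge1/4$, then $s^{-1}|w_k|^2\ge M/16$. By (15), the conditional probability that $|t_k|>M^{-1/4}$ is then at most $e^{-c\sqrt M}$.

If $|w_k|<1/4$, use instead $|z^2-w_k^2|\ge1/2$ and $|\phi_k|,|\psi_k|\le\|X\|$. The standard Gaussian bound $\|X\|\le C$ holds with overwhelming probability. This proves (17). The $\nu$ zero blocks have $\gamma_k\le C$.

Let $\mathcal B$ be the event that (17) holds and $\operatorname{dist}(z,\operatorname{spec}X)\ge d$. It depends only on the diagonal blocks. On it, $s_*\gamma_k\le(1+2M^{-1/4})g(w_k)+C/M$ for $k\le n$. Iterate (16), then apply (10) and Lemma 6:
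$$\mathbb E\big[\mathbf 1_{\mathcal B}\|R\|_{HS}^{2p}\big]\le C_p\,s_*^{-p}\exp\Big(p(1+2M^{-1/4})\int g\rho+C_p\int(g^2+g^p)\rho\Big)\le C_p'\big(M^{3/2}e^{CL}\big)^p.$$
Since $L\le\sqrt{\log M}$ and $p$ is arbitrary, Markov's inequality finishes the proof. ∎

### 3.3 Proof of Proposition 4

For $|z-w|\ge d$, let $S(w)=(z-w)^{-1}$ in the elliptic model and $S(w)=z/(z^2-w^2)$ in the chiral model. Let $S(w)=0$ for $|z-w|<d$. On the support of $\rho$ we have $|S|\le C/\max(|z-w|,d)$. Define
$$m(z)=\frac1n\int S\rho.$$
Lemma 6 gives $|m|\le C$ and $d^2\int|S|^2\rho\le C\int g\rho\le C\log M$.

Apply (10) with $1+h=e^{\pm d\operatorname{Re}S}$. Since $d|S|\le C$,
$$\mathbb E\exp\Big(\pm d\operatorname{Re}\Big[\sum_kS(w_k)-nm\Big]\Big)\le\exp\Big(Cd^2\int|S|^2\rho\Big)\le M^C.$$
The same holds for imaginary parts. So, with overwhelming probability,
$$\Big|\frac1n\sum_kS(w_k)-m\Big|\le\frac{\log^2M}{nd}\le CM^{-1/4}\log^3M.\tag{18}$$

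Now work on the event $\operatorname{dist}(z,\operatorname{spec}X)\ge d$. In the elliptic model, $\operatorname{Tr}R=\sum S(w_k)$. In the chiral model, the two diagonal blocks of $R$ are $z(z^2-\Phi\Psi)^{-1}$ and $z(z^2-\Psi\Phi)^{-1}$. Their traces are $\sum S(w_k)$ and $\sum S(w_k)+\nu/z$. By (18), each of these traces, divided by the corresponding dimension, is $m+O(M^{-1/4}\log^3M)$.

The matrix $X$ has the same law as $UXU^*$, where $U$ is independent of $X$ and Haar distributed on $U(n)$ or $U(n)\times U(n+\nu)$ respectively. Condition on $X$. The trace estimates give
$$\mathbb E_U[u^*URU^*v]=m\,u^*v+O(M^{-1/4}\log^3M).$$

For a uniform unit vector $a\in\mathbb C^k$ and a fixed matrix $B$, we have the standard bound
$$\|a^*Ba-k^{-1}\operatorname{Tr}B\|_{L^p}\le C_p\|B\|_{HS}/k.$$
For independent uniform unit vectors $a\in\mathbb C^k$ and $a'\in\mathbb C^{k'}$, we have $\|a^*Ba'\|_{L^p}\le C_p\|B\|_{HS}/\sqrt{kk'}$. Both follow from the corresponding Gaussian bounds, because the length and direction of a Gaussian vector are independent.

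Apply the first bound, with polarization, to the diagonal blocks of $R$, and the second to the off-diagonal blocks. This gives
$$\big\|u^*URU^*v-\mathbb E_U[u^*URU^*v]\big\|_{L^p(U)}\le C_p\|R\|_{HS}/n.$$
Lemma 7 with $\delta/2$, and Markov's inequality with $p$ large, complete the proof. ∎

## 4. Proofs of the theorems

**Lemma 8.** *For each entry vector $\xi$ satisfying (H), there is a random vector with the same moments of orders one, two and three, which is bounded by a constant depending only on $C_0$.*

**Proof.** Let $T$ be the third moment tensor of $\xi$. Let $u$ be uniform on the cube $[-\sqrt3,\sqrt3]^{\dim\xi}$.

By finite-dimensional duality, there is a polynomial $p_T$ of degree at most three that is orthogonal to all polynomials of degree at most two and satisfies $\mathbb E[p_T(u)u^{\otimes3}]=T$. It depends linearly on $T$. So we can fix $\lambda=\lambda(C_0)\in(0,1)$ with $\lambda|p_T|\le1$ on the cube.

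Let $u'$ have density $1+\lambda p_T$ relative to the law of $u$. It is centred, has identity covariance, and has third moment tensor $\lambda T$. Let $B$ be an independent Bernoulli variable with mean $\lambda^2$. Then $\lambda^{-1}Bu'$ has the required moments. ∎

### Proof of Theorem 2

Let $X^b$ have the independent bounded entry vectors given by Lemma 8. Let $\tilde X^G$ be obtained from $X^G$ by replacing each entry vector of norm greater than $\log N$ by zero. Then $\tilde X^G=X^G$ with overwhelming probability, and the moments change by less than any power of $N$.

Take $m$ from Proposition 4. Let $\mathcal V$ consist of the standard basis and the $O(N)$ vectors required by Proposition 3(ii) for the pair $(X^b,\tilde X^G)$. Put
$$p_n=\mathbb P\big(\mathcal N(X^G)\in\mathcal A,\ \operatorname{dist}(\Gamma,\operatorname{spec}X^G)\ge d\big).$$
Proposition 4 and a union bound over $\Gamma_0\times\mathcal V^2$ give
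$$\mathbb P\big(\mathcal N(\tilde X^G)\in\mathcal A,\ \Lambda(\tilde X^G)\le N^{-0.22}\big)\ge p_n-o(1).$$

Apply Proposition 3(ii) with $\theta=N^{-1/5}$ and $\delta=1/100$, so that $q=N^{-0.22}$. The error is $O(N^{0.04-0.1})$. Hence
$$\mathbb P\big(\mathcal N(X^b)\in\mathcal A,\ \Lambda(X^b)\le2N^{-1/5}\big)\ge p_n-o(1).\tag{19}$$

Next put $\gamma=\omega/20$. Let $\tilde X$ be obtained from $X$ by replacing each entry vector of norm greater than $N^{1/2-\gamma}$ by zero. By (H),
$$\mathbb P(\tilde X\ne X)\le CN^{2-(4+\omega)(1/2-\gamma)}\le CN^{-\omega/4}.$$
A moment of order $r\le3$ of $y_e=N^{-1/2}\xi_e$ changes by at most
$$CN^{-r/2-(1/2-\gamma)(4+\omega-r)}\le CN^{-2}.$$

So Proposition 3(i) applies to the pair $(\tilde X,X^b)$, with the same $m$ and $\mathcal V$, and with $\theta=N^{-\gamma/2}$ and $\delta=\gamma/10$. Here $q=N^{-0.7\gamma}$ exceeds both $N^{-\gamma}$ and $2N^{-1/5}$, and the error is $O(N^{-\gamma/10})$. With (19), this gives $\mathbb P(\mathcal N(X)\in\mathcal A)\ge p_n-o(1)$.

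All errors are uniform in $\mathcal A$, so (1) follows. ∎

### Proof of Theorem 1

*Choice of parameters.* If $\sigma<\infty$, take $L=1$. Then $a_n\asymp\ell$, $b_n\asymp\sqrt s$ and $c_n=x_*$.

If $\sigma=\infty$, take $L=\frac12\sqrt{\log\sigma_n}$. Then
$$\ell=\sqrt s,\qquad a_n=\frac{\ell}{4\sqrt3\,L},\qquad c_n-x_*=(\sqrt3+o(1))L\ell,\qquad a_n\le b_n\to0.$$

In both cases, fix $t$ and $K$. For all sufficiently large fixed $A$, and then large $n$, the region $\mathcal D$ contains
$$\{z:\ \operatorname{Re}z\ge c_n+ta_n,\ |z|\le2K\}.$$
Moreover, $d\le C_1a_n/A$ with $C_1$ independent of $A$. If $s_*=s$, then also $d\le C_1b_n/A$.

*A norm bound.* Latała's theorem [La] states that a real matrix $Y$ with independent centred entries satisfies
$$\mathbb E\|Y\|\le C\Big(\max_i\Big(\sum_j\mathbb EY_{ij}^2\Big)^{1/2}+\max_j\Big(\sum_i\mathbb EY_{ij}^2\Big)^{1/2}+\Big(\sum_{i,j}\mathbb EY_{ij}^4\Big)^{1/4}\Big).$$
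Apply it to the real and imaginary parts of the upper and strictly lower triangular parts of $X$. This gives
$$\mathbb P(\|X\|\ge K)\le C_2/K,\tag{20}$$
with $C_2$ depending only on $C_0$ and $\nu$.

*Proof of (b).* The hypothesis gives $s\ge M^{-3/2}$, so we may take $s_*=s$. Fix finitely many bounded open rectangles, with sides parallel to the axes, in the rescaled plane. Apply (1) to their preimages.

If $\operatorname{dist}(\Gamma,\operatorname{spec}X^G)<d$, the rescaled Gaussian process has a point within $C_1/A$ of the boundary of one of the rectangles. By Theorem A, the upper limit of this probability is at most the probability that $Z_\sigma$ has a point in that closed neighbourhood. This tends to $0$ as $A\to\infty$, because $Z_\sigma$ has a locally integrable intensity.

So the joint counts for $X$ have the same limit as those for $X^G$, namely the counts for $Z_\sigma$. Convergence of these joint counts for all such families of rectangles implies convergence of the point processes.

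*Proof of (c).* For $\hat x$ in a bounded interval, the parameters in (12) satisfy $\mu\asymp M^{-2/3}$ and $\varepsilon+h\asymp M^{-1/3}$. The rescaled Gaussian intensity therefore satisfies
$$a_nb_n\,\rho(c_n+a_n\hat x+ib_n\hat y)\le Ce^{-c\hat y^2},\tag{21}$$
with constants independent of $A$. So no points escape in the $\hat y$ direction, and Theorem A gives (c) for $X^G$.

Now take $s_*=\ell^2$. Apply (1) to finitely many rectangles of the form
$$(c_n+ta_n,\ c_n+t'a_n)\times(-K,K).$$
For large $K$, the Gaussian spectrum is at distance at least $1$ from the horizontal sides with overwhelming probability. By (21), it comes within $d$ of a vertical side with probability $O(1/A)$. Let $n\to\infty$, then $A\to\infty$, and finally $K\to\infty$ using (20). This proves (c).

*Proof of (a).* Take $s_*=\ell^2$, the single rectangle $(c_n+ta_n,K)\times(-K,K)$, and $\mathcal A=\{0\}$.

If every Gaussian eigenvalue has $\hat x_j\le t-C_1/A$, then $\mathcal N(X^G)=0$ and $\operatorname{dist}(\Gamma,\operatorname{spec}X^G)\ge d$. Theorem 2, Theorem A and (20) therefore give
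$$\liminf_n\mathbb P(\max_j\hat x_j\le t)\ge F_\sigma(t-C_1/A)-C_2/K.$$
The function $F_\sigma$ is continuous, since $Z_\sigma$ almost surely has no point on a given vertical line. Letting $A\to\infty$ and then $K\to\infty$ shows that the lower limit is at least $F_\sigma(t)$.

For the opposite inequality, use (b) if $\sigma>0$ and (c) if $\sigma=0$. For every large $T$ they give
$$\liminf_n\mathbb P(\max_j\hat x_j>t)\ge\mathbb P\big(Z_\sigma\text{ meets }(t,T)\times(-T,T)\big).$$
The right side tends to $1-F_\sigma(t)$ as $T\to\infty$. This proves (a). ∎
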